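\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill\vrule height5pt width5pt depth0pt}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Activated random walk on the integers stays active at the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Activated random walk on $\Z$ fixates when the density of particles is below a critical value and stays active when it is above. A long-standing prediction is that it also stays active at the critical value. We prove this for symmetric nearest neighbor jumps, every finite positive sleep rate and every stationary ergodic initial configuration of active particles. The initial configuration need not have any density fluctuations. The result is part of an equivalent characterization of fixation: if only finitely many particles leave each of the two half-lines, then a strict inequality holds on some finite interval, and this inequality forces fixation at a strictly larger density. As a consequence, for Poisson initial conditions the odometer diverges as the density increases to its critical value. The result is then extended to biased nearest neighbor jumps, for a class of initial configurations that includes the i.i.d.\ ones with finite positive variance.

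\bigskip\noindent{\bf AMS Subject Classification (MSC2020):} Primary 60K35; Secondary 60G40, 82C22, 82C27.
\end{abstract}

\section{Introduction and background}

Let $\sigma=\{\sigma_v|\ v\in\Z\}$ be a stationary ergodic sequence of nonnegative integers with finite mean $\rho$, and place $\sigma_v$ active particles at each site $v$. An active particle jumps at rate one, to the right with probability $p\in(0,1)$ and to the left otherwise. When it is alone at its site it falls asleep at rate $\lambda\in(0,\infty)$. A sleeping particle stays where it is, and becomes active when another particle arrives. This system is called {\em activated random walk}. We write $\theta=\lambda/(1+\lambda)$.

We work with the usual site-wise construction \cite{RS,R}. Every site carries an infinite stack of instructions. The instructions are i.i.d., independent of $\sigma$, and equal to {\em sleep}, {\em right} and {\em left} with probabilities $\theta$, $(1-\theta)p$ and $(1-\theta)(1-p)$. A site holding an active particle may be {\em toppled}, which means that its first unused instruction is executed. A left or right instruction moves one particle. A sleep instruction puts the particle to sleep if it is alone, and has no effect otherwise.

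To {\em stabilize} a finite set $V$, one topples sites of $V$ until none holds an active particle. The final configuration and the number $u_V(v)$ of instructions used at $v$ do not depend on the order of the topplings. Moreover $u_V(v)$ is nondecreasing in $V$ and in $\sigma$. The {\em odometer} is
\begin{equation}
u(v)=\sup_V u_V(v)\ .
\end{equation}
Either $u$ is almost surely (a.s.) finite everywhere, and the system {\em fixates}, or $u$ is a.s.\ infinite everywhere, and the system {\em stays active}. Indeed, a site with infinite odometer sends infinitely many particles to both neighbors, and $\sigma$ and the stacks are jointly ergodic. These notions agree with the corresponding ones for the continuous time process \cite{RS,R}.

We will use the following two results. The first is due to Rolla, Sidoravicius and Zindy \cite{RSZ} and the second to Hoffman, Richey and Rolla \cite{HRR}.

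\begin{Theorem}\label{Th:known}
Let $0<\lambda<\infty$ and $0<p<1$.
\begin{description}
\item{\rm(i)} There is a number $\rho_c=\rho_c(\lambda,p)$ such that, for every stationary ergodic $\sigma$, the system fixates if $\rho<\rho_c$ and stays active if $\rho>\rho_c$.
\item{\rm(ii)} If $p=1/2$, then $\rho_c<1$.
\end{description}
\end{Theorem}

Theorem~\ref{Th:known} says nothing about $\rho=\rho_c$. The system is predicted to stay active there; see \cite{DRS,CRS} and the survey \cite{R}. To our knowledge this has been proved only in two limiting cases, in both of which $\rho_c$ is explicit. One is the totally asymmetric walk on $\Z$, where $\rho_c=\theta$ and the argument is due to Hoffman and Sidoravicius. The other is $\lambda=\infty$, where $\rho_c=1$. Both are presented by Cabezas, Rolla and Sidoravicius \cite{CRS}. For $0<p<1$ and finite $\lambda$ the question has remained open even for i.i.d.\ Poisson initial conditions.

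In Section 2 we settle it for $p=1/2$: for every stationary ergodic $\sigma$, the system fixates if and only if $\rho<\rho_c$. See Theorem~\ref{Th:main} and Corollary~\ref{Cor:blowup}. In Section 3 we reach the same conclusion for every $p\in(0,1)$ under a condition on the fluctuations of $\sigma$, which i.i.d.\ sequences with finite positive variance satisfy. The corresponding problem in higher dimensions is not addressed.

The plan of the proof has a parallel in a dichotomy of Kella and Ramasubramanian \cite[Theorem 2.1]{KR} for the Skorohod reflection map on the orthant. They show that a coordinate eventually forgets every addition to the initial condition exactly when its minimal regulator diverges. When the regulator is bounded, they move the bound into the initial condition. That coordinate then needs no regulation, and any further mass given to it is retained. In our problem the sites play the role of time, and the regulator is the number of particles that leave $[1,n]$ through its left end. If this nondecreasing sequence is bounded, we move its final value into the initial condition of a recursion, and then show that there is room for more mass. In \cite{KR} the last step follows from monotonicity and the linear form of the equations. Here room must be found for a positive {\em density} of additional particles, and this is where the work lies.

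The recursion is due to Hoffman, Johnson and Junge \cite{HJJ}, whose paper is the closest to ours. They encode candidate odometers as paths in a process that they call layer percolation, and observe that its law does not depend on the initial configuration. For $p=1/2$ they identify its growth constant with $\rho_c$ and deduce the density conjecture on $\Z$; see \cite{F} for another proof of that conjecture. The paths below are theirs in different notation, and Lemmas~\ref{Lem:shift} and~\ref{Lem:concat} are versions of their arguments, included with proofs for completeness. A growth constant gives the number of particles that an interval of length $n$ can hold up to an error $o(n)$, which does not decide the critical case. What we add is a comparison between the lower and the upper fluctuations of this number (Lemmas~\ref{Lem:tight}--\ref{Lem:stop}). It requires no knowledge of their order of magnitude, nor of the value of $\rho_c$.

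For the divisible sandpile, a linear relative of the model with critical density one, activity at the critical density is known for i.i.d.\ masses with finite positive variance \cite{LMPU,BPS}. There, as for $\lambda=\infty$, the constant configuration is stable, so some fluctuation of the initial masses is needed. Example~\ref{Ex:flat} shows that the present model is different in this respect.

\section{Main results}

In the definitions and lemmas of this section $p\in(0,1)$ is arbitrary. Put $Z_v=\sigma_1+\cdots+\sigma_v$, with $Z_0=0$. Let $A_n$ and $B_n$ be the numbers of particles that leave $[1,n]$ through its left and right ends when it is stabilized. The sequence $A_n$ is nondecreasing, and we denote its limit by $A_\infty$. Similarly, $B^-_\infty$ is the limit of the number of particles that leave $[1-n,0]$ through its right end.

Cut the stack at $v$ at its left instructions. For $j\ge0$, let $\omega_{v,j}$ be the possibly empty word of right and sleep instructions lying between the $j$th and the $(j+1)$st left instruction; $\omega_{v,0}$ is the word preceding the first one. These words are i.i.d., and we add independent copies for $j<0$. We call $\omega=(\omega_{v,j})_{v\ge1,j\in\Z}$ the {\em environment} and $\omega_{v,\cdot}$ its $v$th row. Let $\F_v$ be the $\sigma$-field generated by the first $v$ rows, and let $\omega^{[t]}$ be the environment obtained by deleting the first $t$ rows.

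Let $\gamma_{v,j}$ be the number of right instructions in $\omega_{v,j}$. Define the nondecreasing function $R_v:\Z\to\Z$ by
\begin{equation}
R_v(0)=0,\qquad R_v(j+1)-R_v(j)=\gamma_{v,j}\ .
\end{equation}
Say that $i\in\{0,\ldots,\gamma_{v,j}\}$ is a {\em resting place} of $\omega_{v,j}$ if the $i$th right instruction of this word is immediately followed by a sleep instruction. For $i=0$ this means that the word begins with a sleep instruction, which has probability $\theta$.

Let $c=(c_0,c_1,\ldots)$ be a sequence of integers. A {\em $c$-path} of length $n\le\infty$ is a sequence of integer triples $(\ell_v,i_v,\eps_v)$, $1\le v\le n$, such that, with $s_0=0$ and $s_v=\eps_1+\cdots+\eps_v$:
\begin{description}
\item{P1} $0\le i_v\le\gamma_{v,\ell_v}$.
\item{P2} $\eps_v\in\{0,1\}$, and $\eps_v=1$ only if $i_v$ is a resting place of $\omega_{v,\ell_v}$.
\item{P3} $\ell_1=c_0$ and $\ell_{v+1}=R_v(\ell_v)+i_v+s_v+c_v$.
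\end{description}
For finite $n$ we use P3 to define $\ell_{n+1}$. When $c\equiv0$ we simply speak of a {\em path}. Let $X_n=X_n(\omega)$ be the largest value of $s_n$ over the finitely many paths of length $n$. It is $\F_n$-measurable and does not involve $\sigma$. Set
\begin{equation}
\kappa(p)=\sup_\tau\frac{EX_\tau}{E\tau}\ ,
\end{equation}
where $\tau$ ranges over the bounded $(\F_v)$-stopping times with $\tau\ge1$.

Our main result can now be stated.

\begin{Theorem}\label{Th:main}
Let $p=1/2$ and $0<\lambda<\infty$. For every stationary ergodic $\sigma$ with finite mean $\rho$, the four statements below are equivalent.
\begin{description}
\item{\rm(i)} The system fixates.
\item{\rm(ii)} $A_\infty$ and $B^-_\infty$ are a.s.\ finite.
\item{\rm(iii)} $\rho<\kappa(1/2)$.
\item{\rm(iv)} $\rho<\rho_c$.
\end{description}
In particular, the system stays active when $\rho=\rho_c$.
\end{Theorem}

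We prepare for the proof with two observations and five lemmas.

First, stabilizations give $c$-paths. Stabilize $[1,n]$, let $\ell_v$ and $r_v$ be the numbers of left and right instructions used at $v$, with $\ell_{n+1}=0$, and let $\eps_v$ be the final number of particles at $v$. Then $i_v=r_v-R_v(\ell_v)$ satisfies P1. As all particles are initially active, $\eps_v=1$ is possible only if the last instruction used at $v$ is a sleep instruction, so P2 holds. Counting the particles in $[1,v]$ gives $s_v=Z_v-A_n-r_v+\ell_{v+1}$. Hence,
\begin{equation}\label{eq:stab}
\begin{array}{c}
\mbox{on $\{A_n=a\}$ the stabilization of $[1,n]$ is a $c$-path for $c_v=a-Z_v$,}\\[2pt]
\mbox{with all $\ell_v\ge0$ and $s_n=Z_n-a-B_n$.}
\end{array}
\end{equation}

Second, the continuations of a path of length $t$ are exactly the $c$-paths in $\omega^{[t]}$ with $c_0=\ell_{t+1}$ and $c_v=s_t$ for $v\ge1$. One of them is the {\em greedy} continuation, which takes $i_v=0$ and takes $\eps_v=1$ whenever P2 allows it. If the given path is $\F_t$-measurable, then each later $\ell_v$ is $\F_{v-1}$-measurable. Thus the greedy values $\eps_{t+1},\eps_{t+2},\ldots$ are i.i.d.\ Bernoulli$(\theta)$ and independent of $\F_t$. Since paths can be both continued and truncated,
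\begin{equation}\label{eq:lip}
X_n\le X_{n+t}\le X_n+t\ .
\end{equation}

For a deterministic sequence $c$, put $b_1=c_0$ and $b_{v+1}=R_v(b_v)+c_v$, and define the recentered environment by $(\Theta_c\omega)_{v,j}=\omega_{v,b_v+j}$.

\begin{Lemma}\label{Lem:shift}
$\Theta_c\omega$ is distributed like $\omega$, and for each $k$ the first $k$ rows of $\omega$ and of $\Theta_c\omega$ determine each other. A sequence $(\ell_v,i_v,\eps_v)$ is a $c$-path in $\omega$ if and only if $(\ell_v-b_v,i_v,\eps_v)$ is a path in $\Theta_c\omega$. In particular, the law of the set of sequences $(s_1,\ldots,s_n)$ produced by $c$-paths does not depend on $c$.
\end{Lemma}

\proof Row $v$ is an i.i.d.\ sequence independent of $\F_{v-1}$, and it is shifted by the $\F_{v-1}$-measurable amount $b_v$. This preserves the law. The shifts can be undone one row after another. Finally, the function corresponding to $R_v$ in $\Theta_c\omega$ is $j\mapsto R_v(b_v+j)-R_v(b_v)$, so the statement about paths follows by subtracting the recursion for $b_v$ from P3. \qed

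\begin{Lemma}\label{Lem:concat}
$\min(\kappa(p),\kappa(1-p))\le\rho_c$.
\end{Lemma}

\proof Fix $0<\rho'<\min(\kappa(p),\kappa(1-p))$, so that $\rho'<1$, and a bounded stopping time $\tau\ge1$ with $EX_\tau>\rho'E\tau$. Take the lexicographically first path of length $\tau$ with $s_\tau=X_\tau$. By Lemma~\ref{Lem:shift}, applied conditionally on $\F_\tau$, its continuations correspond to the paths in a new environment, which is distributed like $\omega$ and independent of $\F_\tau$. Repeat the same choice there, and so on. The lengths and gains of the pieces are i.i.d.\ copies of $(\tau,X_\tau)$. We obtain an infinite path with $s_v/v\to EX_\tau/E\tau$ a.s.

Now let $\sigma$ be i.i.d.\ Bernoulli$(\rho')$ and $c_v=-Z_v$. Conditionally on $\sigma$, the environment $\Theta_c\omega$ is distributed like $\omega$. The construction above, applied to it, gives an infinite $c$-path in $\omega$ whose sequence $(s_v)$ is independent of $\sigma$. Since $s_v-Z_v\to\infty$ a.s., for some $k$ the event $\{s_v\ge Z_v-Z_k\mbox{ for all }v>k\}$ has positive probability. It is independent of $\{Z_k=0\}$. Therefore, with positive probability $s_v\ge Z_v$ for all $v$.

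On this event put $r_v=R_v(\ell_v)+i_v$ and $r_0=0$. By P3 and induction, $\ell_1=0$, all $\ell_v$ and $r_v$ are nonnegative, and
\begin{equation}\label{eq:balance}
\sigma_v+r_{v-1}+\ell_{v+1}-\ell_v-r_v=\eps_v
\end{equation}
for $v\ge1$. By P1 and P2, the stack at $v$ has an initial string, of length $U(v)$ say, that contains $\ell_v$ left and $r_v$ right instructions and ends with a sleep instruction if $\eps_v=1$. Since $\rho'<\kappa(1-p)$, the mirror image of this construction succeeds on the negative sites with positive probability, independently, and gives $r_{-1}=0$. If also $\sigma_0=0$, then (\ref{eq:balance}) holds on all of $\Z$, with $U(0)=\ell_0=\eps_0=0$.

In this case $u\le U$, by the least action principle, whose proof we recall. Consider a sequence of topplings that has used at most $U(w)$ instructions at every $w$ and exactly $U(v)$ at $v$. By (\ref{eq:balance}), site $v$ holds at most $\eps_v$ particles. If it holds one, then the last instruction used at $v$ was a sleep instruction. A particle was present at that moment and none has left since. So that particle was alone, fell asleep and has not been woken. In either case $v$ cannot be toppled, which proves $u\le U$.

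Thus $u$ is finite with positive probability, and $\rho'\le\rho_c$ by Theorem~\ref{Th:known}(i). \qed

\medskip
In the next lemma the final value of the regulator is moved into the initial condition. This value is not known in advance, but if it is usually reached early, then a wrong guess is detected early and costs little.

\begin{Lemma}\label{Lem:tight}
Let $\sigma_1,\ldots,\sigma_n$ be deterministic, $1\le K\le n$ and $0<\delta<1/2$. Suppose that the event
\begin{equation}
\Gamma_{n,K}=\{A_K=A_n\le K,\ B_n\le K\}
\end{equation}
has probability at least $1-\delta$. Then for every integer $J\ge1$,
\begin{equation}
P\big(X_n<Z_n-(J+2)K\big)\le2\delta+\Big(1-\frac1{2K+2}\Big)^J .
\end{equation}
\end{Lemma}

\proof Call a possible value $a$ of $A_K$ bad if $P(\Gamma_{n,K}^c|A_K=a)>2\delta$. The bad values have total probability at most $1/2$, and they include all possible values above $K$. Hence there is a value $a\le K$ which is not bad and has $P(A_K=a)\ge1/(2K+2)$.

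Put $c_v=a-Z_v$. By (\ref{eq:stab}) and Lemma~\ref{Lem:shift}, we have $X_n(\Theta_c\omega)\ge Z_n-2K$ on $\Gamma_{n,K}\cap\{A_K=a\}$. Also, $\{A_K=a\}=\{\Theta_c\omega\in H\}$ for a set $H$ of environments which depends only on the first $K$ rows. As $\Theta_c\omega$ is distributed like $\omega$,
\begin{equation}\label{eq:H}
P(\omega\in H)\ge\frac1{2K+2},\qquad P(X_n<Z_n-2K\,|\,\omega\in H)\le2\delta\ .
\end{equation}
Let $\nu$ be the least $j\ge0$ with $\omega^{[jK]}\in H$. These events depend on disjoint blocks of rows. So $P(\nu\ge J)=(1-P(\omega\in H))^J$, and $\omega^{[\nu K]}$ has the law of $\omega$ conditioned on $H$. We may take $\ell_v=i_v=\eps_v=0$ for $v\le\nu K$ and then follow any path in $\omega^{[\nu K]}$. Together with (\ref{eq:lip}) this gives
\[
X_n(\omega)\ge X_{n+\nu K}(\omega)-\nu K\ge X_n(\omega^{[\nu K]})-\nu K\ ,
\]
and the result follows from (\ref{eq:H}). \qed

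\medskip
Lemma~\ref{Lem:tight} shows that a large shortfall of $X_n$ is rare, but it gives no useful bound on its size. For this we make several independent attempts on the {\em same} sites, in different parts of the stacks. For an integer $N\ge1$, call a $c$-path of length $n$ {\em $N$-confined} if
\begin{equation}
\ell_v\ge0\quad(1\le v\le n),\qquad s_v+c_v<N\quad(0\le v\le n)\ .
\end{equation}

\begin{Lemma}\label{Lem:strips}
Let $c$ be deterministic. Suppose that with probability at least $q$ there is an $N$-confined $c$-path of length $n$ with $s_n\ge y$. Then for every integer $k\ge1$,
\begin{equation}\label{eq:strips}
P\big(X_n<y-3kN/\theta\big)\le(1-q)^k+e^{-k/4}\ .
\end{equation}
\end{Lemma}

\proof Let $t=\lceil2kN/\theta\rceil$, so that $t\le3kN/\theta$, and let $(g_v)$ be the sequence $(s_v)$ of the greedy path. By the Chernoff bound, $P(g_t<kN)\le e^{-t\theta/8}\le e^{-k/4}$. We argue conditionally on $\F_t$, on the event $\{g_t\ge kN\}$.

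For $0\le j\le k$, let the $j$th path of length $t$ be greedy until $s_v=jN$ and take $i_v=\eps_v=0$ afterwards. Its first coordinates satisfy $\ell^j_{v+1}=R_v(\ell^j_v)+\min(g_v,jN)$. By induction they are nondecreasing in $j$, and then $x_j=\ell^j_{t+1}$ satisfies $x_{j+1}-x_j\ge N$. Define
\begin{equation}\label{eq:lines}
b^j_1=x_j-c_0,\qquad b^j_{v+1}=R_{t+v}(b^j_v)+jN-c_v\ ,
\end{equation}
and, for $j<k$, let $w^j_v=b^{j+1}_v-b^j_v$. Then $w^j_1\ge N$ and, inductively,
\begin{equation}\label{eq:width}
w^j_{v+1}=R_{t+v}(b^j_v+w^j_v)-R_{t+v}(b^j_v)+N\ge N\ .
\end{equation}

For $0\le j<k$ form an environment $\omega^j$ by setting
\begin{equation}
\omega^j_{v,m}=\omega_{t+v,\,b^j_v+m}\qquad\mbox{for }0\le m<w^j_v\ ,
\end{equation}
and filling all other entries with new independent words. For fixed $v$ the intervals $[b^j_v,b^{j+1}_v)$ are disjoint and $\F_{t+v-1}$-measurable. Hence, given $\F_{t+v-1}$ and the new words used in earlier rows, the $v$th rows of $\omega^0,\ldots,\omega^{k-1}$ are independent and have the original law. It follows that these $k$ environments are, given $\F_t$, independent copies of $\omega$. With conditional probability at least $1-(1-q)^k$, one of them contains an $N$-confined $c$-path $(\ell_v,i_v,\eps_v)$ with $s_n\ge y$. Say it is $\omega^j$, and write $R^j_v$ for the functions associated with $\omega^j$.

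We claim that $0\le\ell_v<w^j_v$ for $1\le v\le n$, so that this $c$-path reads none of the new words. The lower bound is part of confinement, and $\ell_1=c_0<N\le w^j_1$. If $\ell_v<w^j_v$, then $R^j_v(\ell_v)+i_v\le R^j_v(\ell_v+1)\le R^j_v(w^j_v)$, and so by (\ref{eq:width})
\[
\ell_{v+1}=R^j_v(\ell_v)+i_v+s_v+c_v<R^j_v(w^j_v)+N=w^j_{v+1}\ .
\]
This proves the claim. Consequently $R^j_v(\ell_v)=R_{t+v}(b^j_v+\ell_v)-R_{t+v}(b^j_v)$, and adding (\ref{eq:lines}) to P3 gives
\[
b^j_1+\ell_1=x_j,\qquad b^j_{v+1}+\ell_{v+1}=R_{t+v}(b^j_v+\ell_v)+i_v+jN+s_v\ .
\]
Thus $(b^j_v+\ell_v,i_v,\eps_v)$ continues the $j$th path in $\omega$. Therefore $X_{t+n}\ge y$, and $X_n\ge y-t$ by (\ref{eq:lip}). \qed

\medskip
The last lemma weighs the shortfall against the upper fluctuations. Given $\rho\ge0$ and $0<q<1$, let $M_n$ be the least nonnegative integer for which
\begin{equation}\label{eq:M}
P\Big(\max_{1\le m\le n}(X_m-\rho m)>M_n\Big)\le q\ .
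\end{equation}

\begin{Lemma}\label{Lem:stop}
Suppose that there are a constant $C$ and an infinite set $\cN$ of positive integers such that, along $\cN$:
\begin{description}
\item{\rm(a)} The random variables $D_n=(\rho n-X_n)^+$ are tight.
\item{\rm(b)} $M_n\to\infty$.
\item{\rm(c)} For each large $n$ there are a deterministic $c$ and an $N\le CM_n$ such that, with probability at least $q$, some $N$-confined $c$-path of length $n$ has $s_n\ge\rho n-C$.
\end{description}
Then $\rho<\kappa(p)$.
\end{Lemma}

\proof By (c) and Lemma~\ref{Lem:strips}, for large $n\in\cN$ and all $k\ge1$,
\[
P(D_n>C+3CkM_n/\theta)\le(1-q)^k+e^{-k/4}\ .
\]
Thus $D_n/M_n$ is bounded in $L^2$. By (a) and (b) it tends to zero in probability, so $ED_n=o(M_n)$.

Let $\tau$ be the first $m\in[1,n]$ with $X_m-\rho m>M_n-1$, and let $\tau=n$ if there is none. For large $n$, the minimality of $M_n$ implies that such an $m$ exists with probability greater than $q$. When there is none, $X_\tau-\rho\tau\ge-D_n$. Hence
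\begin{equation}
E(X_\tau-\rho\tau)\ge q(M_n-1)-ED_n\ ,
\end{equation}
which is positive for large $n\in\cN$. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{Th:main}:}
\begin{description}
\item{(i)$\Rightarrow$(ii)} We have $A_\infty\le u(1)$ and $B^-_\infty\le u(0)$.

\item{(iii)$\Rightarrow$(iv)} This is Lemma~\ref{Lem:concat}.

\item{(iv)$\Rightarrow$(i)} This is Theorem~\ref{Th:known}(i).

\item{(ii)$\Rightarrow$(iii)} We choose a deterministic initial configuration and use it to verify the hypotheses of Lemma~\ref{Lem:stop}. Write $P_\sigma$ for the probability over the stacks with $\sigma$ held fixed, and put
\begin{equation}\label{eq:phi}
\varphi_K(\sigma)=P_\sigma(A_K\ne A_\infty\mbox{ or }A_\infty>K)+P_\sigma(B^-_\infty>K)\ .
\end{equation}
By (ii), $\varphi_K(\sigma)\to0$ for almost every $\sigma$. By Egorov's theorem the convergence is uniform on a set $G$ of positive probability. Let $(S^n\sigma)_v=\sigma_{v+n}$. By monotonicity in the interval and translation invariance of the stacks, whenever $\sigma\in G$, $S^n\sigma\in G$ and $n\ge K$,
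\begin{equation}\label{eq:good}
P_\sigma(\Gamma_{n,K}^c)\le\varphi_K(\sigma)+\varphi_K(S^n\sigma)\le\delta_K\ ,
\end{equation}
where $\delta_K=2\sup_G\varphi_K\to0$.

We now use Atkinson's recurrence theorem \cite{A}: if $S$ is an ergodic automorphism of a probability space, $f$ is integrable with mean zero and $P(G)>0$, then for almost every $x\in G$ there are infinitely many $n\ge1$ with $S^nx\in G$ and $|\sum_{j=0}^{n-1}f(S^jx)|<1$. Taking $f(\sigma)=\sigma_1-\rho$, we obtain a configuration $\sigma\in G$ and an infinite set $\cN$ with
\begin{equation}\label{eq:return}
S^n\sigma\in G\quad\mbox{and}\quad Z_n\ge\rho n-1\qquad\mbox{for }n\in\cN\ .
\end{equation}
This $\sigma$ is fixed from now on.

{\em Hypothesis (a).} This follows from (\ref{eq:good}), (\ref{eq:return}) and Lemma~\ref{Lem:tight}, on taking first $K$ and then $J$ large.

For the rest of the proof fix $K$ with $\delta_K\le1/2$, and define $M_n$ with
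\begin{equation}\label{eq:q}
q=\frac1{6(K+1)^2}\ .
\end{equation}

{\em Hypothesis (b).} Since $X_n\ge0$, (a) implies $\liminf_{n\in\cN}EX_n/n\ge\rho$. So Lemma~\ref{Lem:concat} and Theorem~\ref{Th:known}(ii) give $\rho\le\kappa(1/2)\le\rho_c<1$. By (a) and Fatou's lemma there is an $L$ such that, with probability at least $1/2$, $X_n-\rho n\ge-L$ for infinitely many $n$. Given $x>0$, choose an integer $k$ with $k(1-\rho)>x+L$, and let $H_x=\{\sup_m(X_m-\rho m)>x\}$. Continuing an optimal path greedily shows that
\[
P(H_x|\F_n)\ge\theta^k\qquad\mbox{on }\{X_n-\rho n\ge-L\}\ .
\]
By L\'evy's zero-one law, $P(H_x)\ge1/2>q$. Hence $M_n>x$ for all large $n$.

{\em Hypothesis (c).} Let $n\in\cN$, $n\ge K$. By (\ref{eq:good}) and (\ref{eq:q}) there are $a,b\in\{0,\ldots,K\}$ with
\begin{equation}\label{eq:ab}
P_\sigma(A_n=a,\ B_n=b)\ge3q\ .
\end{equation}
Put $c_v=a-Z_v$, and let $s_v$ be the number of particles left in $[1,v]$ by the stabilization of $[1,n]$. By (\ref{eq:stab}) and Lemma~\ref{Lem:shift}, $s_v\le X_v(\Theta_c\omega)$ on $\{A_n=a\}$. So (\ref{eq:M}) gives
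\begin{equation}\label{eq:forward}
P_\sigma(A_n=a,\ s_v>\rho v+M_n\mbox{ for some }v\le n)\le q\ .
\end{equation}
Since $p=1/2$, reflecting $[1,n]$ and exchanging left with right preserves the law of the stacks. The same argument, read from the other end, gives
\begin{equation}\label{eq:backward}
P_\sigma(B_n=b,\ s_n-s_v>\rho(n-v)+M_n\mbox{ for some }v\le n)\le q\ .
\end{equation}
On the event in (\ref{eq:ab}) we have $s_n=Z_n-a-b\ge\rho n-2K-1$. Put $W=M_n+2K+1$. By (\ref{eq:ab})--(\ref{eq:backward}), with probability at least $q$ there is a $c$-path satisfying
\begin{equation}\label{eq:tube}
s_n\ge\rho n-2K-1,\qquad -W\le s_v-\rho v\le M_n\quad(0\le v\le n)\ .
\end{equation}
Condition (\ref{eq:tube}) involves only the sequence $(s_v)$. By Lemma~\ref{Lem:shift} the same statement therefore holds for $c'$-paths, where $c'_v=W-\lceil\rho v\rceil$. A $c'$-path satisfying (\ref{eq:tube}) has $0\le s_v+c'_v\le M_n+W$, and then P3 gives $\ell_v\ge0$ by induction. It is thus $N$-confined with $N=M_n+W+1=2M_n+2K+2$. In view of (b), this proves (c).

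Lemma~\ref{Lem:stop} now yields (iii). \qed
\end{description}

\begin{Remark}
\rm Neither the finiteness of $\lambda$ nor the assumption that the particles are initially active can be dropped. If $\lambda=\infty$, then $\sigma\equiv1$ has critical density and fixates at once. The step that fails is the verification of (b), which uses $\rho_c<1$. If sleeping particles are allowed initially, then there are stable configurations of every density in $[0,1]$.
\end{Remark}

The following example shows that activity at the critical density does not depend on finding overloaded regions in the initial configuration.

\begin{Example}\label{Ex:flat}
\rm Let $p=1/2$, let $\xi$ be uniform on $[0,1)$ and put
\[
\sigma_v=\lfloor\rho_c(v+1)+\xi\rfloor-\lfloor\rho_cv+\xi\rfloor\ .
\]
This sequence is stationary and ergodic with mean $\rho_c$; for rational $\rho_c$ it is periodic with a uniform phase. The number of particles in any interval of $n$ sites differs from $\rho_cn$ by less than one. By Theorem~\ref{Th:main} the system nevertheless stays active.
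\end{Example}

The theorem also describes the approach to the critical point from below. Let $\sigma^\rho_v$, $\rho\ge0$, be independent rate one Poisson processes, one for each site $v$. Let $u^\rho$ be the odometer of $\sigma^\rho$, with the same stacks for all $\rho$.

\begin{Corollary}\label{Cor:blowup}
If $p=1/2$, then $u^\rho(0)\uparrow\infty$ a.s.\ as $\rho\uparrow\rho_c$. In particular, the probability that the origin is never occupied tends to zero.
\end{Corollary}

\proof For every finite $V$, a.s.\ $\sigma^\rho$ and $\sigma^{\rho_c}$ agree on $V$ when $\rho$ is close enough to $\rho_c$. Exchanging the two suprema gives
\[
\sup_{\rho<\rho_c}u^\rho(0)=\sup_V\sup_{\rho<\rho_c}u^\rho_V(0)=u^{\rho_c}(0)=\infty\ .
\]
If the origin is never occupied, then $u^\rho(0)=0$. \qed

\section{Extensions}

We now allow a bias, so that $p\in(0,1)$ is arbitrary. Lemmas~\ref{Lem:shift}--\ref{Lem:stop} remain available. However, (\ref{eq:backward}) does not, because the environments read from the two ends of an interval have different laws. In its place we use the fact that a true stabilization already has $\ell_v\ge0$. This requires the following assumption on the initial configuration.

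\begin{description}
\item{(H)} There are $\alpha>0$ and numbers $d_n\to\infty$ such that, for infinitely many $n$, with probability at least $\alpha$,
\begin{equation}\label{eq:fluct}
Z_n-\rho n\ge d_n\quad\mbox{and}\quad\min_{0\le v\le w\le n}\big(Z_w-Z_v-\rho(w-v)\big)\ge-d_n\ .
\end{equation}
\end{description}

By stationarity, (H) holds for $\sigma$ if and only if it holds for its mirror image.

\begin{Theorem}\label{Th:biased}
Let $0<p<1$ and $0<\lambda<\infty$, and let $\sigma$ be stationary and ergodic with finite mean $\rho$. If {\rm(H)} holds, then the system fixates if and only if $\rho<\rho_c$.
\end{Theorem}

\proof By Theorem~\ref{Th:known}(i) we need only show that fixation implies $\rho<\rho_c$. It suffices to show that it implies $\rho<\kappa(p)$. Indeed, the mirror image of the system then gives $\rho<\kappa(1-p)$, and Lemma~\ref{Lem:concat} applies.

Assume fixation, so that $A_\infty$ and $B^-_\infty$ are a.s.\ finite. Define $\varphi_K$ by (\ref{eq:phi}), and choose the set $G$ of uniform convergence with $P(G)>1-\alpha/2$. Let $\cN$ be the infinite set in (H). For each $n\in\cN$ we can then pick a deterministic configuration $\sigma$, depending on $n$, which satisfies $\sigma\in G$, $S^n\sigma\in G$ and (\ref{eq:fluct}). The bound (\ref{eq:good}) holds for these configurations. So by Lemma~\ref{Lem:tight} the variables $(Z_n-X_n)^+$, $n\in\cN$, are tight. As $Z_n\ge\rho n+d_n$, it follows that
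\begin{equation}\label{eq:gain}
P(X_n-\rho n>d_n/2)\to1\qquad\mbox{along }\cN\ .
\end{equation}
Fix $K$ with $\delta_K\le1/2$, and define $q$ by (\ref{eq:q}) and $M_n$ by (\ref{eq:M}). By (\ref{eq:gain}), hypothesis (a) of Lemma~\ref{Lem:stop} holds, and $M_n\ge d_n/2$ for large $n\in\cN$, which gives (b).

For (c), choose $a,b$ as in (\ref{eq:ab}) and put $c_v=a-Z_v$. The proof of (\ref{eq:forward}) did not use symmetry. Hence, with probability at least $2q$, the stabilization of $[1,n]$ is a $c$-path with $\ell_v\ge0$, $s_n\ge\rho n-2K$ and $s_v\le\rho v+M_n$ for all $v\le n$. By (\ref{eq:fluct}), for large $n\in\cN$ it satisfies
\[
s_v+c_v\le M_n+(\rho v-Z_v)+K\le M_n+d_n+K\le3M_n+K\qquad(0\le v\le n)\ .
\]
It is therefore $N$-confined with $N=3M_n+K+1$. Lemma~\ref{Lem:stop} gives $\rho<\kappa(p)$. \qed

\begin{Example}
\rm Suppose that $n^{-1/2}(Z_{\lfloor nt\rfloor}-\rho nt)$, $0\le t\le1$, converges in distribution, as a process, to a nondegenerate driftless Brownian motion. With positive probability the limit stays within $1/4$ of the function $t\mapsto2t$, so (H) holds with $d_n=\sqrt n$. By Donsker's theorem this covers all i.i.d.\ configurations with finite positive variance. In particular, for every $p\in(0,1)$ and $\lambda\in(0,\infty)$, the system started from an i.i.d.\ Poisson configuration of critical density stays active. Corollary~\ref{Cor:blowup} therefore holds for all these parameters, with the same proof.
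\end{Example}

For $p=1/2$, Theorem~\ref{Th:main} shows that (H) is unnecessary. We do not know whether it can also be removed when $p\ne1/2$.

\end{document}
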